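\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\z}{{\bf z}}
\newcommand{\e}{{\bf e}}
\newcommand{\p}{{\bf p}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\CC}{{\bf C}}
\newcommand{\EE}{{\bf E}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cO}{{\cal O}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]

\begin{document}

\begin{center}
{\LARGE \bf Homogenization and analyticity of the effective conductivity in percolating media}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The effective conductivity and the diffusivity of Bernoulli bond percolation on $\ZZ^d$, $d\geq 2$, are shown to be real analytic on the whole supercritical interval $p_c<p\leq 1$. They were previously known to be infinitely differentiable. The result for the conductivity extends to networks made from several phases, each with an arbitrary law of conductances on $[0,\infty]$. The effective conductivity is analytic in the volume fractions whenever the conducting edges are supercritical and the perfectly conducting edges are subcritical. The proof rewrites a change of volume fractions as a small bounded perturbation of the resistivity of one fixed medium. The energy estimate then controls this perturbation uniformly in the size of the sample.
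\end{abstract}

{\bf Abbreviated title.} Analyticity of the effective conductivity
\bigskip

\section{\bf Introduction}

The conductivity of a random mixture depends on the proportions of its constituents. When one constituent is an insulator this dependence is singular at the percolation threshold. This paper asks whether there are any other singularities. Far above the threshold the mixture still contains arbitrarily long cracks, and the current concentrates at their tips and in the bridges across them. In other disordered systems rare defects produce functions that are smooth but not analytic \cite{griffiths}.

We show that this does not happen for the effective conductivity of a network with independent edges. No ellipticity or moment condition is placed on the conductances.

Let $d\geq2$ and let $\mu_0,\ldots,\mu_n$ be probability laws on $[0,\infty]$, one for each phase. The volume fractions $\p=(p_0,\ldots,p_n)$ lie in the simplex $\Delta=\{p_i\geq0,\ \sum p_i=1\}$. Independently for each nearest neighbor edge $e$ of $\ZZ^d$ we draw a phase $i_e$ with law $\p$ and then a conductance $c_e$ with law $\mu_{i_e}$. Thus $c_e$ has law $\mu_\p=\sum p_i\mu_i$. An edge is called open if $c_e>0$. The critical probability for bond percolation on $\ZZ^d$ is written $p_c$.

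Suppose first that the conductances are bounded. The effective conductivity is
\begin{equation}
\sigma(\p)=\inf_\varphi\sum_{k=1}^d\EE\left[c_{(0,\e^k)}\left(\delta_{k1}+\varphi\circ\tau_{\e^k}-\varphi\right)^2\right].
\label{effective}
\end{equation}
Here $(\tau_\x c)_e=c_{e+\x}$, and $\varphi$ ranges over bounded measurable functions of finitely many conductances. In the general case let $\sigma^K(\p)$ be the effective conductivity for the conductances $\min(c_e,K)$, and define $\sigma(\p)$ as the increasing limit of $\sigma^K(\p)$ as $K\to\infty$.

The quantity (\ref{effective}) is the one measured on large samples. Put $V_N=\{0,\ldots,N-1\}^d$ and let $E_N$ be the set of edges with an endpoint in $V_N$. Edges are oriented along the positive axes, and $\nabla u(e)$ is the increment of $u$ along $e$. For bounded conductances let $u_N$ minimize $\sum_{e\in E_N}c_e|\nabla u(e)|^2$ among potentials with $u(\x)=x_1$ outside $V_N$. The mean energy in the $i^{th}$ phase and the conductivity of the sample are
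\begin{equation}
{\cal E}^i_N(\p)=N^{-d}\,\EE\sum_{e\in E_N}\one_{\{i_e=i\}}\,c_e|\nabla u_N(e)|^2,
\qquad \sigma_N(\p)=\sum_{i=0}^n{\cal E}^i_N(\p).
\label{sample}
\end{equation}
The following fact is standard, and its short proof is recalled in Section 4.

\begin{Theorem}
{\rm Homogenization Theorem}\\
For bounded conductances $\lim_{N\to\infty}\sigma_N(\p)=\sigma(\p)$.
\label{homog}
\end{Theorem}

Bond percolation is the case in which $c_e=1$ with probability $p$ and $c_e=0$ otherwise. Let $\theta(p)$ be the probability that the origin lies in the infinite cluster. For $p>p_c$ the walk on this cluster that crosses each open edge at rate one rescales to a Brownian motion with covariance $D(p)I$, where
\begin{equation}
D(p)=2\sigma(p)/\theta(p)>0,
\label{einstein}
\end{equation}
see \cite{dfgw}, \cite{bb}, \cite{mp}. Our main result is the following.

\begin{Theorem}
{\rm Analyticity for Bond Percolation}\\
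For every $d\geq2$ the conductivity $\sigma(p)$ and the diffusivity $D(p)$ are real analytic on $(p_c,1]$. In particular their expansions in powers of $1-p$ have a positive radius of convergence.
\label{perc}
\end{Theorem}

For multi-phase networks we introduce the set
\begin{equation}
\cO=\left\{\p\in\Delta:\ \mu_\p((0,\infty])>p_c\ \hbox{ and }\ \mu_\p(\{\infty\})<p_c\right\}.
\label{region}
\end{equation}
A function is called analytic on $\cO$ if it is the sum of a convergent power series near each point of $\cO$. Points on the boundary of $\Delta$ are included.

\begin{Theorem}
{\rm Analyticity for Multi-phase Networks}\\
For arbitrary laws $\mu_0,\ldots,\mu_n$ on $[0,\infty]$ the effective conductivity $\sigma(\p)$ is finite and analytic on $\cO$.
\label{multi}
\end{Theorem}

Georgakopoulos and Panagiotis \cite{gp} proved that $\theta$ is analytic on $(p_c,1]$ for every $d\geq2$. Theorem \ref{perc} therefore follows from (\ref{einstein}) and Theorem \ref{multi} with $\mu_0=\delta_0$ and $\mu_1=\delta_1$. Adding the phase $\mu_2=\delta_\infty$ covers mixtures of an insulator, a normal conductor and a superconductor. It is shown in Section 4 that neither threshold in (\ref{region}) can be moved.

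The proof also describes how the energy is shared among the phases.

\begin{Theorem}
{\rm Analyticity of the Phase Energies}\\
For bounded conductances each ${\cal E}^i_N$ converges on $\cO$ to an analytic function. The convergence of ${\cal E}^i_N$ and of $\sigma_N$ is locally uniform on $\cO$, together with all derivatives in $\p$.
\label{phase}
\end{Theorem}

The proof of Theorem \ref{phase} builds on the perturbation argument that Lipton \cite{lipton} used to bound field concentrations in two-scale media. There a small bounded term is added to the conductivity. The energy estimate controls the resulting change of the solution uniformly in the length scale, with no regularity theory. One may therefore pass to the homogenization limit and then compare powers of the perturbation parameter. The proof of Theorem \ref{multi} has a similar step, for complex parameters and to all orders.

A change of volume fraction is not a small perturbation in this sense. It changes a few conductances by a large amount, and closing a single edge can force the current around an arbitrarily long crack. The new step is an exact change of variables that turns it into a small perturbation, see (\ref{rho}) and (\ref{fixed}). The law of the medium is transported by moves that resample a whole defect at once, inside a well connected layer through which the current can be diverted. The amplitude of a move is exponentially small in the size of the defect, while the cost of the diversion is polynomial.

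We close by describing earlier work. The regularity of $\sigma(p)$ for percolation was studied by Kozlov \cite{kozlov}. Gu and Zhao \cite{guzhao} extended his result and proved that $\sigma$ and $D$ are infinitely differentiable in the supercritical phase. To our knowledge this was the strongest result available, and it left analyticity open. Expansions in the volume fraction for uniformly elliptic media are developed in \cite{mourrat} and \cite{dg}. Analyticity in the conductivities of the phases, for a fixed geometry, is classical \cite{golden}. Corrector estimates for degenerate networks, such as those of \cite{ad} and \cite{gloriaqi}, are not needed here.

Several of our tools have earlier sources. The representation of different product laws in one Hilbert space appears in \cite{mookerjee} and \cite{lov}. Transporting a state by a generator made of local terms is in the spirit of quasi-adiabatic continuation \cite{hw}. Lemma \ref{local} is a version of Robinson's commutator estimate for quantum spin systems \cite{robinson}. Surrounding bad blocks by good ones is standard in percolation \cite{ap}, and it is applied to analyticity in \cite{gp}.

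\section{\bf Derivation of the analyticity}

Fix $\p^0\in\cO$, $N\geq1$ and $K\geq1$, and set $a_e=\min(c_e,K)^{1/2}$. The constants $C$, $r$ and $\kappa$ below depend only on $d$, $\p^0$ and the laws $\mu_i$. They never depend on $N$ or $K$. For $\beta=(\beta_0,\ldots,\beta_n)$ real and small, let $\sigma_N^K(\p,\beta)$ be the conductivity of the sample with conductances $a_e^2/(1+\beta_{i_e})$.

We begin by placing all nearby media in one Hilbert space. The state of an edge is $\omega_e=(i_e,c_e)$, and on the set of states we put the measure $\nu=\sum_i\delta_i\otimes\mu_i$. Let $s^0=(\sqrt{p^0_i})_{i}$ and
$$W_r=\{w\in\CC^{n+1}:\ w\cdot s^0=0,\ |w|<r\},\qquad r\leq 1/2,$$
where the dot product is bilinear. For $w\in W_r$ and $0\leq t\leq1$ set
\begin{equation}
s(t)=\frac{s^0+tw}{(1+t^2\,w\cdot w)^{1/2}},\qquad \psi_t(i,c)=s_i(t).
\label{path}
\end{equation}
With a dot for $d/dt$ we have
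\begin{equation}
\int\psi_t^2\,d\nu=1,\qquad\int\psi_t\dot\psi_t\,d\nu=0.
\label{normal}
\end{equation}
For real $w$ the measure $\psi_1^2\nu$ is the law of an edge at the volume fractions $\p(w)=(s_i(1)^2)_i$.

Let $\Omega$ be the set of configurations $\omega$ on all edges of $\ZZ^d$. Let $\lambda$ be the product measure on $\Omega$ with factor $\nu$ for $e\in E_N$ and factor $\psi_0^2\nu$ for every other edge. Put
$$H=L^2(\Omega,\lambda),\qquad\Psi_t(\omega)=\prod_{e\in E_N}\psi_t(\omega_e).$$
Note that $\Vert\Psi_0\Vert=1$.

Random edge fields $v=(v_e)_{e\in E_N}$ form the space $\cH=H^{E_N}$. Operators on $H$ act on $\cH$ componentwise. For a set of edges $X$ the projection onto the components $e\in X$ is written $\chi_X$. On both spaces $\Vert\cdot\Vert$ is the Hilbert norm, $\langle\cdot,\cdot\rangle$ is the {\em bilinear} pairing, and $T$ denotes the transpose for this pairing. An operator on $H$ is {\em supported on} $X$ if it is the tensor product of an operator in the variables $(\omega_e)_{e\in X}$ with the identity in the other variables. A matrix of operators is supported on $X$ if all its entries are.

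The current associated with $v$ is $av=(a_ev_e)$. Its divergence at a vertex is the net flow out of that vertex. Let $Z\subset\cH$ be the closed subspace of fields for which $av$ has zero divergence at every vertex of $V_N$, for almost every $\omega$. Let $P$ be the orthogonal projection onto $Z$. Define $\cL:\cH\to H$ and $\hat\beta:\cH\to\cH$ by
$$\cL v=\sum_{e\in E_N}\nabla x_1(e)\,a_ev_e,\qquad(\hat\beta v)_e=\beta_{i_e}v_e.$$

\begin{Theorem}
{\rm Thomson Variational Principle}\\
For real $w$ and $\beta$,
\begin{equation}
N^d\sigma_N^K(\p(w),\beta)=\max_{v\in Z,\ v\ {\rm real}}\left\{2\langle\Psi_1,\cL v\rangle-\langle v,(I+\hat\beta)v\rangle\right\}.
\label{thomson}
\end{equation}
\end{Theorem}

To see this fix $\omega$ and put $b_e=(1+\beta_{i_e})^{1/2}$. The minimal energy is the squared distance from $(a/b)\nabla x_1$ to the space of fields $(a/b)\nabla\zeta$ with $\zeta=0$ outside $V_N$. This is the maximum of $2(a/b)\nabla x_1\cdot v'-|v'|^2$ over the orthogonal complement of that space. Now set $v=\Psi_1(\omega)v'/b$, multiply by $\Psi_1(\omega)^2$ and integrate. For $\beta=0$ the maximizer is $\Psi_1a\nabla u_N$, with $u_N$ computed for the conductances $a_e^2$.

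Three lemmas are needed. The first moves $\Psi_0$ to $\Psi_1$ by local operations.

\begin{Lemma}
{\rm Transport Lemma}\\
There are $r,\kappa,C>0$ such that for every $N$ there is a countable family of moves $\alpha$ with the following properties. A move consists of finite edge sets $\Lambda_\alpha\subset X_\alpha$, with $X_\alpha$ connected and meeting $E_N$, an event $S_\alpha$, a number $\epsilon_\alpha>0$, and operators $Y_\alpha=Y_\alpha(t,w)$ on $H$ supported on $X_\alpha$.
\begin{itemize}
\item[(a)] $Y_\alpha$ is continuous in $(t,w)$, holomorphic in $w\in W_r$ and real for real $w$. Moreover $Y_\alpha^T=-Y_\alpha$ and $\sum_\alpha Y_\alpha\Psi_t=\dot\Psi_t$.
\item[(b)] $Y_\alpha=Y_\alpha\one_{S_\alpha}$, and $Y_\alpha$ commutes with multiplication by every bounded function of the edges outside $\Lambda_\alpha$.
\item[(c)] $|X_\alpha|^2\exp(\kappa|X_\alpha|)\Vert Y_\alpha\Vert\leq|w|\epsilon_\alpha$, and $\sum_{\alpha:\,f\in X_\alpha}\epsilon_\alpha\leq C$ for every edge $f$.
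\end{itemize}
\label{transport}
\end{Lemma}

The second lemma diverts the current away from the edges that a move can alter.

\begin{Lemma}
{\rm Rerouting Lemma}\\
The moves can be chosen so that for each $\alpha$ there is a real matrix $R_\alpha(\omega)$ acting on $\CC^{E_N}$, depending measurably on $(\omega_e)_{e\in X_\alpha}$, with
\begin{equation}
R_\alpha-I=\chi_{X_\alpha}(R_\alpha-I)\chi_{X_\alpha},\qquad\Vert R_\alpha-I\Vert\leq C|X_\alpha|.
\label{rbound}
\end{equation}
For $\omega\in S_\alpha$ and $v\in\CC^{E_N}$ the field $R_\alpha v$ vanishes on $\Lambda_\alpha$. If in addition $av$ has zero divergence in $V_N$, then so does $aR_\alpha v$.
\label{reroute}
\end{Lemma}

Every $X_\alpha$ meets $E_N$, so (c) gives $\sum_\alpha\epsilon_\alpha\leq C|E_N|$. Hence for fixed $N$ the series
$$Y=\sum_\alpha Y_\alpha,\qquad\tilde Y=\sum_\alpha Y_\alpha R_\alpha$$
converge in norm, uniformly in $t$ and $w$. Define invertible operators $U_t$ on $H$ and $\tilde U_t$ on $\cH$ by
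\begin{equation}
\frac{d}{dt}U_t=YU_t,\qquad\frac{d}{dt}\tilde U_t=\tilde Y\tilde U_t,\qquad U_0=I,\quad\tilde U_0=I.
\label{flows}
\end{equation}
Picard iteration shows that they are holomorphic in $w$ and real for real $w$. From (a),
\begin{equation}
U_t^T=U_t^{-1},\qquad U_t\Psi_0=\Psi_t.
\label{orth}
\end{equation}
For complex $w$ the norm of $U_t$ can grow exponentially with $N^d$. The third lemma shows that conjugation of a local operator is unaffected by this growth.

\begin{Lemma}
{\rm Conjugation Lemma}\\
If $r$ is small enough, then every matrix of operators $A$ supported on a finite set $X$ satisfies
\begin{equation}
\Vert U_t^{-1}AU_t\Vert\leq2\exp(\kappa|X|)\Vert A\Vert,\qquad 0\leq t\leq1,\quad w\in W_r.
\label{conj}
\end{equation}
\label{local}
\end{Lemma}

\noindent We first deduce the theorems. Lemma \ref{local} is proved afterwards, and Lemmas \ref{transport} and \ref{reroute} are proved in Section 3.

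\medskip
{\bf Proof of Theorem \ref{multi}.}
{\em Step 1. The constraint is preserved.} For every $v\in\cH$ and $f\in E_N$ we have
\begin{equation}
a_fY_\alpha(R_\alpha v)_f=Y_\alpha\,a_f(R_\alpha v)_f.
\label{commute}
\end{equation}
For $f\notin\Lambda_\alpha$ this is the commutation property in (b). For $f\in\Lambda_\alpha$ both sides vanish, because $Y_\alpha=Y_\alpha\one_{S_\alpha}$ and $\one_{S_\alpha}(R_\alpha v)_f=0$. Thus the divergence of $aY_\alpha R_\alpha v$ is $Y_\alpha\one_{S_\alpha}$ applied to the divergence of $aR_\alpha v$. Lemma \ref{reroute} now gives $\tilde YZ\subset Z$. Therefore $\tilde U_t$ maps $Z$ onto $Z$.

{\em Step 2. The perturbed resistivity.} Put $B_t=U_t^{-1}\tilde U_t$. By (\ref{flows}),
$$\dot B_t=G_tB_t,\qquad G_t=\sum_\alpha U_t^{-1}Y_\alpha(R_\alpha-I)U_t.$$
Lemma \ref{local}, (c) and (\ref{rbound}) bound the norm of the term with index $\alpha$ by $C|w|\epsilon_\alpha$. The projections $\chi_{X_\alpha}$ commute with $U_t$ and $Y_\alpha$. Hence the Cauchy--Schwarz inequality and (c) give
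$$|\langle v',G_tv\rangle|\leq C|w|\sum_\alpha\epsilon_\alpha\Vert\chi_{X_\alpha}v'\Vert\,\Vert\chi_{X_\alpha}v\Vert\leq C|w|\,\Vert v'\Vert\,\Vert v\Vert.$$
It follows that $\Vert B_t-I\Vert\leq C|w|$.

Now allow $\beta$ to be complex. The operator $\hat\beta$ is diagonal and each entry is supported on one edge. So Lemma \ref{local} gives $\Vert U_1^{-1}\hat\beta U_1\Vert\leq C|\beta|$. After decreasing $r$ we obtain, for $w\in W_r$ and $|\beta|<r$,
\begin{equation}
\rho=B_1^T\left(I+U_1^{-1}\hat\beta U_1\right)B_1,\qquad\Vert\rho-I\Vert\leq C(|w|+|\beta|)\leq\frac12.
\label{rho}
\end{equation}

{\em Step 3. The load changes by a surface term.} Define $h_t\in Z$ by $\langle h_t,v\rangle=\langle\Psi_t,\cL\tilde U_tv\rangle$ for $v\in Z$. From (\ref{thomson}) at $w=0$, $\beta=0$ we have
$$\Vert h_0\Vert^2=N^d\sigma_N^K(\p^0,0).$$
Identity (\ref{commute}) gives $\cL Y_\alpha R_\alpha=Y_\alpha\cL R_\alpha$. Together with (a) this yields, for $v\in Z$,
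\begin{equation}
\frac{d}{dt}\langle h_t,v\rangle=\langle\Psi_t,(\cL\tilde Y-Y\cL)\tilde U_tv\rangle
=\sum_\alpha\langle\Psi_t,Y_\alpha\cL(R_\alpha-I)\tilde U_tv\rangle.
\label{load}
\end{equation}

Suppose that all vertices of $X_\alpha$ lie in $V_N$. Since $\tilde U_tv\in Z$, on $S_\alpha$ the current $a(R_\alpha-I)\tilde U_tv$ has zero divergence in $V_N$. It is carried by $X_\alpha$, so it has zero divergence everywhere. It is therefore orthogonal to $\nabla x_1$, and the move contributes nothing to (\ref{load}).

For any other move the connected set $X_\alpha$ contains one of the $2dN^{d-1}$ edges that leave $V_N$. Writing $\sum'$ for the sum over these moves, we have $\sum'\epsilon_\alpha\leq CN^{d-1}$. By (\ref{orth}) the term with index $\alpha$ in (\ref{load}) equals
$$\left\langle\Psi_0,\,U_t^{-1}Y_\alpha\cL(R_\alpha-I)U_t\;\chi_{X_\alpha}B_tv\right\rangle.$$
The operator $Y_\alpha\cL(R_\alpha-I)$ is supported on $X_\alpha$, and $\Vert\cL\chi_{X_\alpha}\Vert\leq(K|X_\alpha|)^{1/2}$. Lemma \ref{local}, (c) and the Cauchy--Schwarz inequality then give
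$$\left|\frac{d}{dt}\langle h_t,v\rangle\right|\leq CK^{1/2}{\sum}'\epsilon_\alpha\Vert\chi_{X_\alpha}B_tv\Vert\leq C(KN^{d-1})^{1/2}\Vert v\Vert.$$
Consequently
\begin{equation}
\Vert h_1\Vert^2\leq2N^d\sigma_N^K(\p^0,0)+CKN^{d-1}.
\label{hbound}
\end{equation}

{\em Step 4. The energy estimate.} For real $w$ and $\beta$ replace $v$ by $\tilde U_1v=U_1B_1v$ in (\ref{thomson}). Step 1 and (\ref{orth}) show that
\begin{equation}
N^d\sigma_N^K(\p(w),\beta)=\max_{v\in Z,\ v\ {\rm real}}\left\{2\langle h_1,v\rangle-\langle v,\rho v\rangle\right\}.
\label{fixed}
\end{equation}
Apart from the surface term in the load, this is the problem at $\p^0$ with the identity replaced by the resistivity $\rho$. Its Euler equation is
\begin{equation}
v\in Z,\qquad P\rho v=h_1.
\label{euler}
\end{equation}
By (\ref{rho}) this equation has a unique solution for all complex $w\in W_r$ and $|\beta|<r$. The solution is holomorphic in $(w,\beta)$ and satisfies $\Vert v\Vert\leq2\Vert h_1\Vert$. Thus $F_N^K(w,\beta)=N^{-d}\langle h_1,v\rangle$ is holomorphic and equals $\sigma_N^K(\p(w),\beta)$ at real points. By (\ref{hbound}),
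\begin{equation}
|F_N^K(w,\beta)|\leq4\sigma_N^K(\p^0,0)+CK/N.
\label{uniform}
\end{equation}

{\em Step 5. Passage to the limit.} Fix $K$. By Theorem \ref{homog} the functions $F_N^K$ converge at real points as $N\to\infty$. They are uniformly bounded, and the real points form a set of uniqueness. By Vitali's theorem they converge locally uniformly to a holomorphic function $F^K$, and
$$|F^K|\leq4\sigma^K(\p^0)\leq4\sigma(\p^0).$$
The right side is finite by (\ref{finite}) below. Since $r$ does not depend on $K$, we can apply Vitali's theorem again to $F^K(w,0)$ as $K\to\infty$. The limit is a holomorphic function $F$ on $W_r$ with $F(w)=\sigma(\p(w))$ for real $w$.

It remains to return to the variables $\p$. Relabel the phases so that $p^0_0>0$. The components $s_1,\ldots,s_n$ of $s(1)$ are holomorphic coordinates near $w=0$. If $p_i^0>0$, then $s_i=\sqrt{p_i}$ is holomorphic in $p_i$. If $p_i^0=0$, then $F$ is even in $s_i$ at real points, and hence at all nearby points. It is then a holomorphic function of $p_i=s_i^2$. Thus $\sigma$ extends holomorphically to a neighborhood of $(p^0_1,\ldots,p^0_n)$ in $\CC^n$. \qed

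\medskip
{\bf Proof of Theorem \ref{phase}.}
Take $K$ larger than all the conductances. The change of variables just made applies also to $F_N^K(w,\beta)$. So the functions $\sigma_N^K(\p,\beta)$ extend holomorphically to a fixed complex neighborhood of $(\p^0,0)$ and converge there with all their derivatives. Differentiating (\ref{thomson}) at its maximizer gives
$$\frac{\partial\sigma_N^K}{\partial\beta_i}(\p,0)=-{\cal E}^i_N(\p).$$
This is the network form of the identity behind the localization lemmas of \cite{lipton}, and the theorem follows from it. \qed

\medskip
{\bf Proof of Lemma \ref{local}.}
We have $\frac{d}{dt}U_t^{-1}AU_t=U_t^{-1}[A,Y(t)]U_t$. Since $Y$ is bounded for fixed $N$, iteration gives
\begin{equation}
U_t^{-1}AU_t=A+\sum_{k\geq1}\int_{t\geq t_1\geq\cdots\geq t_k\geq0}[\cdots[A,Y(t_1)],\cdots,Y(t_k)]\,dt_1\cdots dt_k.
\label{dyson}
\end{equation}
For an operator presented as a sum $A'=\sum_jA_j$, with $A_j$ supported on a finite set $X_j$, put $|A'|_\gamma=\sum_j\exp(\gamma|X_j|)\Vert A_j\Vert$. The commutator $[A_j,Y_\alpha]$ is supported on $X_j\cup X_\alpha$, and it vanishes unless these two sets meet. By (c) we can choose $r$ so that
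$$\sum_{\alpha:\,f\in X_\alpha}\exp(\kappa|X_\alpha|)\Vert Y_\alpha\Vert\leq\kappa/4\qquad\hbox{for every edge }f.$$
Then for $0\leq\gamma'<\gamma\leq\kappa$,
$$|[A',Y]|_{\gamma'}\leq\frac\kappa2\sum_j|X_j|\exp(\gamma'|X_j|)\Vert A_j\Vert\leq\frac{\kappa\exp(-1)}{2(\gamma-\gamma')}\,|A'|_\gamma.$$
Apply this $k$ times, lowering $\gamma$ from $\kappa$ to $0$ in equal steps. The domain of integration has volume at most $1/k!$, so the $k^{th}$ term of (\ref{dyson}) has norm at most
$$\frac{k^k\exp(-k)}{2^k\,k!}\exp(\kappa|X|)\Vert A\Vert\leq2^{-k}\exp(\kappa|X|)\Vert A\Vert.$$
Summation over $k$ gives (\ref{conj}). \qed

\section{\bf Explicit construction of the moves}

This section proves Lemmas \ref{transport} and \ref{reroute}. Distances and diameters are taken in the maximum norm. The word connected always refers to nearest neighbor paths.

For an integer $L\geq2$ and $\z\in\ZZ^d$ introduce the cube and the block
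$$Q_\z=L\z+\{0,\ldots,L-1\}^d,\qquad Q^+_\z=\bigcup_{|\z'-\z|\leq1}Q_{\z'}.$$
The labels $\z$ are called sites, to distinguish them from the vertices of the network. An edge lies in a set of vertices if both its endpoints do. Given $M\geq1$, a site $\z$ is {\em good} if the following three conditions hold, and {\em bad} otherwise.
\begin{itemize}
\item[(G1)] The open edges in $Q^+_\z$ have a cluster that meets all $2d$ faces of $Q^+_\z$ and contains every open path in $Q^+_\z$ of diameter at least $L$. We call it the crossing cluster.
\item[(G2)] No path in $Q^+_\z$ of diameter at least $L$ consists of edges with $c_e>M$.
\item[(G3)] No edge in $Q^+_\z$ has $0<c_e<1/M$.
\end{itemize}
The crossing clusters of two good nearest neighbors intersect. Indeed, either one contains a path of diameter at least $L$ in the overlap of the two blocks.

We use three known facts.
\begin{itemize}
\item[(F1)] If edges are open independently with a fixed probability greater than $p_c$, then the probability of (G1) tends to one as $L\to\infty$. See \cite{ap} and Section 7.4 of \cite{grimmett}.
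\item[(F2)] In bond percolation with parameter less than $p_c$, the diameter of the cluster of the origin has an exponential tail. See Chapter 5 of \cite{grimmett}.
\item[(F3)] Let $\Gamma\subset\ZZ^d$ be finite and connected, and let $\partial\Gamma$ be the set of sites at distance one from $\Gamma$. For each component $W$ of $\ZZ^d\setminus\Gamma$ the set $W\cap\partial\Gamma$ is connected. See \cite{timar}.
\end{itemize}

The constants are chosen in the following order. Set $\delta=(2d)^{-2}\exp(-2)$ and pick $0<\eta<1$ with $2^{5^d}\eta^{15^{-d}}\leq(\delta/2)^2$. Since $\p^0\in\cO$, there is $M_0\geq1$ with $\mu_{\p^0}((M_0,\infty])<p_c$. By (F1) and (F2) we can fix $L$ so that, at $\p^0$, conditions (G1) and (G2) hold with probability at least $1-\eta/4$ for every $M\geq M_0$. We then fix $M\geq M_0$ so that (G3) holds with probability at least $1-\eta/4$.

Put $\kappa=1/(d(9L)^d)$. Finally take $r$ so small that the following two statements hold for all $w\in W_r$ and $0\leq t\leq1$. First, $|s(t)|^{2/\kappa}\leq2$. Second, a site is bad with probability at most $\eta$ under every product law in which each edge has volume fractions $\p^0$ or $(|s_i(t)|^2/|s(t)|^2)_i$. This is possible because a block contains a fixed finite number of edges.

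Under any such law, and for any given set of at most $5^dm$ sites,
\begin{equation}
{\rm Prob}\left(\hbox{at least $5^{-d}m-3^d$ of these sites are bad}\right)\leq\eta^{-1}(\delta/2)^{2m}.
\label{peierls}
\end{equation}
Indeed, on this event at least $15^{-d}m-1$ bad sites lie in one residue class modulo $3$, and their blocks are disjoint. A union bound over subsets bounds the probability by $2^{5^dm}\eta^{15^{-d}m-1}$.

Recall that at most $(2d)^{2m}$ connected sets of $m$ sites contain a given site. Together with (\ref{peierls}) this shows that, almost surely at $\p^0$, the set of sites within distance $2$ of a bad site has only finite components. This property is unaffected by changing finitely many edges, so it holds $\lambda$-almost everywhere.

\medskip
{\bf Proof of Lemma \ref{transport}.}
Fix $e\in E_N$ and let $\z(e)$ be the site whose cube contains the initial vertex of $e$. Call a site $\z$ {\em marked} if it is bad or if $e$ lies in $Q^+_\z$. The marks do not depend on $\omega_e$. Consider the set of sites within distance $2$ of a marked site, and let $\Gamma(e)$ be its component containing $\z(e)$. It is finite $\lambda$-almost everywhere.

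For a finite connected set of sites $\Gamma$ put
$$\Gamma^\circ=\{\z:\ \hbox{all sites within distance $2$ of $\z$ are in $\Gamma$}\},\qquad Q_\Gamma=\bigcup_{\z\in\Gamma}Q_\z.$$
A move is a pair $\alpha=(e,\Gamma)$ with $e\in E_N$ and $\z(e)\in\Gamma^\circ$. We write $m=|\Gamma|$ and define the following objects.
\begin{itemize}
\item $A_\alpha$ is the event $\Gamma(e)=\Gamma$.
\item $\Lambda_\alpha$ is the set of edges lying in $Q^+_\z$ for some $\z\in\Gamma^\circ$. It contains $e$, and its vertices lie in $Q_\Gamma$.
\item $X_\alpha$ is the set of edges lying in the union of the cubes $Q_\z$ with $\z$ within distance $4$ of $\Gamma$. It is connected and $\kappa|X_\alpha|\leq m$.
\item $S_\alpha$ is the event that all sites of $\partial\Gamma$ are good and that no edge $f\notin\Lambda_\alpha$ with an endpoint in $Q_\Gamma$ has $0<c_f<1/M$.
\item $D_\alpha$ is the event that $\Gamma^\circ$ contains at least $5^{-d}m-3^d$ bad sites.
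\end{itemize}
The event $A_\alpha$ is determined by the marks within distance $3$ of $\Gamma$, and hence by the edges of $X_\alpha\setminus\{e\}$. The event $D_\alpha$ depends only on $\Lambda_\alpha$. Sites of $\partial\Gamma$ are at distance at least $3$ from $\Gamma^\circ$, so
\begin{equation}
Q^+_\z\ \hbox{contains no vertex of}\ \Lambda_\alpha\quad\hbox{for }\z\in\partial\Gamma.
\label{apart}
\end{equation}
Thus $S_\alpha$ depends only on $X_\alpha\setminus\Lambda_\alpha$.

We claim that
\begin{equation}
A_\alpha\subset S_\alpha\cap D_\alpha.
\label{inclusion}
\end{equation}
On $A_\alpha$ every marked site within distance $2$ of $\Gamma$ belongs to $\Gamma^\circ$. In particular the sites of $\partial\Gamma$ are good. If an edge with $0<c_f<1/M$ has an endpoint in $Q_\z$ with $\z\in\Gamma$, then $\z$ is bad, so $\z\in\Gamma^\circ$ and $f\in\Lambda_\alpha$. Hence $S_\alpha$ holds. Every site of $\Gamma$ is within distance $2$ of a marked site, so $\Gamma^\circ$ contains at least $5^{-d}m$ marked sites. At most $3^d$ blocks contain $e$, so $D_\alpha$ holds as well.

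Let $y_e$ be the operator acting in the variable $\omega_e$ by
$$y_e\phi=\dot\psi_t\int\psi_t\phi\,d\nu-\psi_t\int\dot\psi_t\phi\,d\nu.$$
Then $y_e^T=-y_e$ and $\Vert y_e\Vert\leq C|w|$. By (\ref{normal}) we have $y_e\psi_t=\dot\psi_t$. Put $\Phi=\prod_{f\in\Lambda_\alpha\cap E_N}\psi_t(\omega_f)$ and
$$\Pi_\alpha\phi=\Phi\int\Phi\,\phi\,d\lambda_{\Lambda_\alpha},$$
where only the variables in $\Lambda_\alpha$ are integrated. Then $\Pi_\alpha^T=\Pi_\alpha$ and $\Pi_\alpha\Psi_t=\Psi_t$. For real $w$ this operator represents the resampling of $\Lambda_\alpha$. We define
\begin{equation}
Y_\alpha=y_e\one_{A_\alpha}\Pi_\alpha+\Pi_\alpha\one_{A_\alpha}y_e.
\label{move}
\end{equation}
This operator is supported on $X_\alpha$, is antisymmetric, and depends on $(t,w)$ as required in (a).

The event $A_\alpha$ does not depend on $\omega_e$. So $\one_{A_\alpha}$ commutes with $y_e$, and integration in $\omega_e$ with (\ref{normal}) gives $\Pi_\alpha\one_{A_\alpha}y_e\Psi_t=0$. Hence $Y_\alpha\Psi_t=\one_{A_\alpha}y_e\Psi_t$. For fixed $e$ the events $A_{(e,\Gamma)}$ partition $\Omega$ up to a null set. Therefore
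$$\sum_\alpha Y_\alpha\Psi_t=\sum_{e\in E_N}y_e\Psi_t=\dot\Psi_t,$$
which proves (a).

Each factor in (\ref{move}) commutes with functions of the edges outside $\Lambda_\alpha$, and $\one_{S_\alpha}$ is such a function. With (\ref{inclusion}) this proves (b).

To prove (c) note that $\Vert\Phi\Vert^2\leq|s(t)|^{2|\Lambda_\alpha|}\leq2^m$, where the norm is that of $L^2(\lambda_{\Lambda_\alpha})$. The normalized density $|\Phi|^2/\Vert\Phi\Vert^2$ defines a product law to which (\ref{peierls}) applies. Hence
$$\Vert\Pi_\alpha\one_{A_\alpha}\Vert=\Vert\one_{A_\alpha}\Pi_\alpha\Vert\leq\Vert\one_{D_\alpha}\Pi_\alpha\Vert=\Vert\one_{D_\alpha}\Phi\Vert\,\Vert\Phi\Vert\leq\eta^{-1/2}\delta^m.$$
Thus $\Vert Y_\alpha\Vert\leq C|w|\delta^m$, and the first inequality in (c) holds with
$$\epsilon_\alpha=Cm^2(2d)^{-2m}\exp(-m).$$
If $X_\alpha$ contains a given edge, there are at most $9^d(2d)^{2m}$ choices for $\Gamma$ with $m$ sites, and then at most $dL^dm$ choices for $e$. The sum in (c) is therefore at most $C\sum_m m^3\exp(-m)<\infty$. \qed

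\medskip
{\bf Proof of Lemma \ref{reroute}.}
Fix $\alpha=(e,\Gamma)$ and drop it from the notation. Off $S$ we put $R=I$. From now on $\omega\in S$.

{\em Step 1. The edges to be cleared.} Enlarge $\Lambda$ to $\Lambda'$ by adding all paths that start at a vertex of $\Lambda$ and consist of edges outside $\Lambda$ with $c_f>M$. Let $O$ be the set of vertices of $\Lambda'$. If such a path left $Q_\Gamma$ it would enter a cube $Q_\z$ with $\z\in\partial\Gamma$. By (\ref{apart}) it would then contain a path of diameter at least $L$ in $Q^+_\z$, contrary to (G2). Hence $O\subset Q_\Gamma$. Every edge $f\notin\Lambda'$ with an endpoint in $O$ lies in $X$ and has $a_f^2\leq M$.

Identify all vertices outside $V_N$ to a single vertex $g$, the ground. This gives a finite graph with edge set $E_N$, and we write $\bar O$ for the image of $O$ in it. We use two spanning subgraphs. The graph ${\cal G}$ has the open edges outside $\Lambda$. The smaller graph ${\cal G}_0$ has the edges of $X\setminus\Lambda$ with $c_f\geq1/M$.

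{\em Step 2. Two vertices of $\bar O$ that are joined in ${\cal G}$ are joined in ${\cal G}_0$.} Every vertex of $\bar O$ is joined in ${\cal G}_0$ to the image of a vertex of $\Lambda$. So it suffices to consider two vertices $\x,\y$ of $\Lambda$.

Let $W$ be a component of $\ZZ^d\setminus\Gamma$. By (F3) the crossing clusters of the good sites in $W\cap\partial\Gamma$ form one connected set ${\cal C}_W$. By (\ref{apart}) and (G3) its edges lie in $X\setminus\Lambda$ and have $c_f\geq1/M$.

Consider an open path in $\ZZ^d$ that starts at a vertex of $\Lambda$ and uses no edge of $\Lambda$. Each of its vertices in a cube $Q_\z$ with $\z\in W\cap\partial\Gamma$ belongs to ${\cal C}_W$. This follows from (G1), because the path started outside $Q^+_\z$. An excursion of the path outside $Q_\Gamma$ stays in the cubes of a single component $W$. It begins in ${\cal C}_W$, and if it returns to $Q_\Gamma$ it also ends in ${\cal C}_W$. We replace every returning excursion by a path in ${\cal C}_W$. The edges of the path with an endpoint in $Q_\Gamma$ lie in $X\setminus\Lambda$, and they have $c_f\geq1/M$ by the definition of $S$. This proves the assertion when $\x$ and $\y$ are joined by an open path in $\ZZ^d$ that avoids the edges of $\Lambda$.

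Otherwise each of $\x$ and $\y$ is joined by such a path, possibly of length zero, to a vertex outside $V_N$. Call a site {\em outer} if its cube is not contained in $V_N$. The outer sites form a connected set, since $d\geq2$. The crossing cluster of a good outer site contains a vertex outside $V_N$, since it meets every face of its block. For the path from $\x$ there are three cases.
\begin{itemize}
\item[(i)] It ends in $Q_\Gamma$. Then $\x$ is joined to $g$ in ${\cal G}_0$.
\item[(ii)] It ends in a cube of $W$, and $W\cap\partial\Gamma$ contains an outer site. Then $\x$ is joined in ${\cal G}_0$ to ${\cal C}_W$, and hence to $g$.
\item[(iii)] It ends in a cube of $W$, and $W\cap\partial\Gamma$ contains no outer site. Then $W$ contains an outer site and no path of outer sites can leave $W$. So $W$ contains all outer sites, and the path from $\y$ also ends in a cube of $W$. Both $\x$ and $\y$ are joined to ${\cal C}_W$ in ${\cal G}_0$.
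\end{itemize}
The same alternatives hold for $\y$. If (iii) occurs for either vertex we are done. If it does not, both vertices are joined to $g$.

{\em Step 3. The new current.} In each component of ${\cal G}_0$ choose a root, taking $g$ as the root of its own component. For $\x\in O\cap V_N$ let $\pi_\x$ be the unit current along a simple path in ${\cal G}_0$ from $\x$ to its root. These choices are made by a fixed rule depending only on ${\cal G}_0$.

Given $v\in\CC^{E_N}$, let $J=a(v-\chi_{\Lambda'}v)$ and let $q_\x$ be the divergence of $J$ at $\x$. Define
\begin{equation}
Rv=v-\chi_{\Lambda'}v-\sum_{\x\in O\cap V_N}q_\x\,\pi_\x/a,
\label{defr}
\end{equation}
where $\pi_\x/a$ is zero off the path. Then $R$ depends only on the edges of $X$, it satisfies $R-I=\chi_X(R-I)\chi_X$, and $Rv$ vanishes on $\Lambda$. Step 1 and the definition of ${\cal G}_0$ give
$$\sum_{\x\in O\cap V_N}|q_\x|\leq2(M|X|)^{1/2}|v|,\qquad|\pi_\x/a|\leq(M|X|)^{1/2}.$$
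Hence $\Vert R-I\Vert\leq1+2M|X|$, which proves (\ref{rbound}).

Suppose now that $av$ has zero divergence in $V_N$. Divergences on a finite graph sum to zero, so $av$ has zero divergence at $g$ too. The divergence of $J$ therefore vanishes outside $\bar O$. Since $J$ is carried by ${\cal G}$, its divergence sums to zero over each component of ${\cal G}$. By Step 2 it also sums to zero over each component of ${\cal G}_0$.

The current $aRv=J-\sum q_\x\pi_\x$ can have nonzero divergence only at a root. At a root in $V_N$ its divergence is the sum of the $q_\x$ over that component, which is zero. Thus $aRv$ has zero divergence in $V_N$. \qed

\section{\bf The large sample limit and optimality of the thresholds}

We first supply the two elementary facts used in Section 2. We then examine the conditions defining $\cO$.

\medskip
{\bf Proof of Theorem \ref{homog}.}
Let $\varphi$ be admissible in (\ref{effective}). Use the trial potential equal to $x_1+\varphi\circ\tau_\x$ in $V_N$ and to $x_1$ outside. The edges leaving $V_N$ contribute $O(N^{d-1})$ to its energy. It follows that $\limsup\sigma_N\leq\sigma$.

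Conversely write $u_N=x_1+\zeta(\x;c)$. By truncation we may take $|\zeta|\leq N$. Selecting the minimizer of least Euclidean norm subject to this bound makes $\zeta$ measurable. The set $E_N$ has $\ell=N^{d-1}(N+1)$ edges in each direction. Put $\varphi(c)=\ell^{-1}\sum_\y\zeta(\y;\tau_{-\y}c)$. Then
$$\delta_{k1}+\varphi\circ\tau_{\e^k}-\varphi=\ell^{-1}\sum_{\y:\,(\y,\y+\e^k)\in E_N}\nabla u_N\big((\y,\y+\e^k);\tau_{-\y}c\big).$$
Jensen's inequality and translation invariance give $\sigma\leq\ell^{-1}N^d\sigma_N\leq\sigma_N$. \qed

\medskip
Next suppose that $0\leq M<\infty$ and $\mu_\p((M,\infty])<p_c$. Let $\varphi$ be the minimum of $x_1$ over the cluster of the origin formed by the edges with $c_e>M$. By (F2) it is square integrable. The potential $x_1+\varphi\circ\tau_\x$ is constant on each such cluster. For $K>M$ we approximate $\varphi$ in $L^2$ by bounded functions of finitely many truncated conductances in (\ref{effective}). This bounds $\sigma^K(\p)$ independently of $K$ and gives
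\begin{equation}
\sigma(\p)\leq dM\left(1+2(\EE\varphi^2)^{1/2}\right)^2.
\label{finite}
\end{equation}
Such an $M$ exists whenever $\mu_\p(\{\infty\})<p_c$. Hence $\sigma$ is finite on $\cO$.

If $\mu_\p((0,\infty])<p_c$, we may take $M=0$ in (\ref{finite}), and $\sigma(\p)=0$. If $\mu_\p([\gamma,\infty])>p_c$ for some $0<\gamma<\infty$, then monotonicity bounds $\sigma(\p)$ below by $\gamma$ times the conductivity of supercritical bond percolation. The latter is positive by (\ref{einstein}). This shows that $\sigma>0$ on $\cO$. Letting $\gamma\to\infty$ shows that $\sigma(\p)=\infty$ when $\mu_\p(\{\infty\})>p_c$.

Thus $\sigma$ vanishes identically below the first threshold in (\ref{region}) and is infinite above the second. Between them it is positive, finite and analytic. The two percolation thresholds are therefore its only possible singularities. The behavior at the thresholds themselves is not addressed here.

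\end{document}
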